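\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\wM}{\widetilde M}
\newcommand{\bw}{\overline w}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the ergodicity of Finsler surfaces without focal points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Is the geodesic flow of a closed Finsler surface of nonpositive flag curvature and negative Euler characteristic ergodic? For Riemannian metrics this was recently established by F.~Rodriguez Hertz, J.~Rodriguez Hertz and W.~Wu. We prove that the flow is ergodic, and Bernoulli, for every smooth Finsler metric, reversible or not, and that it suffices to exclude focal points. The main step needs no restriction on the dimension or on the sign of the curvature: if the geodesics with vanishing flag curvature have positive Liouville measure, then the universal cover is bi-Lipschitz equivalent to Euclidean space.
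\end{abstract}

\maketitle

\section{Introduction}

The ergodic theory of geodesic flows in variable curvature begins with a theorem of E.~Hopf from 1939.

\begin{theorem}[\cite{Ho1}]
The geodesic flow of a closed Riemannian surface of negative curvature is ergodic with respect to the Liouville measure.
\end{theorem}

If the curvature $K$ is only nonpositive, there may be geodesics along which it vanishes identically. Ya.~Pesin \cite{Pe} proved ergodicity on the complement of these flat geodesics. Whether they can have positive measure remained open for decades, see \cite[Question 6.1.1]{BM}. W.~Wu \cite{Wu} excluded this when $\{K<0\}$ has finitely many components, and \cite{WLW} treats Riemannian surfaces without focal points under an additional hypothesis. Further partial results are due to F.~Liu and X.~Liu \cite{LL} and to T.~Lefeuvre \cite{Le}. The question was answered in 2026.

\begin{theorem}[\cite{RRW}]\label{thm:rrw}
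The geodesic flow of a $C^{3+\mathrm{Lip}}$ Riemannian metric of nonpositive curvature on a closed connected surface of negative Euler characteristic is ergodic with respect to the Liouville measure.
\end{theorem}

An extension to Riemannian rank one manifolds is announced in \cite{RRW}.

Here we study the problem for Finsler metrics. Their geodesic flows include, up to a change of time, the high energy levels of all Tonelli Hamiltonians. Negative flag curvature implies the Anosov property \cite{Fo}, and topological transitivity is known under much weaker conditions \cite{CGR}. To our knowledge, ergodicity in nonpositive flag curvature was open. The new difficulty is that the flag curvature is a function on the unit tangent bundle. Its vanishing along one geodesic says nothing about the geodesics that cross it.

All manifolds below are connected. Finsler metrics are $C^\infty$ off the zero section and strongly convex, and they need not be reversible. A metric has \emph{no focal points} if the norm of every nontrivial Jacobi field vanishing at a time $t_0$ increases strictly as $t$ moves away from $t_0$ in either direction. This holds if the flag curvature is nonpositive. Our main result is the following.

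\setcounter{theorem}{3}
\begin{theorem}\label{thm:main}
Let $F$ be a Finsler metric without focal points on a closed surface $M$ with $\chi(M)<0$. Then the geodesic flow of $F$ is ergodic, and Bernoulli, with respect to the Liouville measure.
\end{theorem}

For $C^\infty$ metrics this contains Theorem \ref{thm:rrw}. We call a geodesic \emph{flat} if all flag curvatures whose flagpole is tangent to it vanish. Theorem \ref{thm:main} rests on a statement about flat geodesics that holds for every closed Finsler manifold.

\setcounter{theorem}{2}
\begin{theorem}\label{thm:flat}
Let $(M,F)$ be a closed Finsler manifold of dimension $n\ge2$. If the unit vectors tangent to flat geodesics form a set of positive Liouville measure, then the universal cover $\wM$ is bi-Lipschitz equivalent to $\R^n$. In particular, $\pi_1(M)$ has polynomial growth.
\end{theorem}

We outline the proof. The curvature vanishes to infinite order along almost every flat geodesic. Such a geodesic is therefore the core of a strip of small width $\rho$ that behaves like a flat strip for times up to any prescribed power of $1/\rho$. We compare the set of cores with its images under small rotations of the unit spheres. If the sets overlap substantially, many strips cross at a small angle, and they later lie side by side and form wider strips. If they do not, their union is a set of larger measure whose elements are cores of almost equally wide strips. The total measure is finite, so the first case must occur with a definite frequency. Any given width is then reached in $O(\log(1/\rho))$ steps, each of which shortens the strips only by a constant factor.

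Widening strips by means of crossings at small angles is an idea from polygonal billiards \cite{GKT}, and it also occurs in the closing lemma for flat strips \cite{CX}. The slow drift of nearby orbits is used as in M.~Ratner's work on horocycle flows \cite{Ra}. The alternative described above keeps the total loss polynomial in $\rho$. This is what allows us to work with strips that are only approximately flat.

\begin{example}
In Theorem \ref{thm:flat} one cannot conclude that the curvature vanishes. On a torus let $F(x,v)=|v|+\kappa\,h(x)\beta(v)$, where $\kappa>0$ is small, $h$ is smooth and nonconstant, and $\beta$ is smooth off the origin and positively homogeneous of degree one. Suppose that $\beta=0$ on one open cone and $\beta=|v|$ on another. The straight lines with directions in the first cone are flat geodesics. On the second cone $F$ agrees with a nonflat Riemannian metric.
\end{example}

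For $n\ge3$ a geodesic can carry a parallel normal Jacobi field without being flat. We do not settle the ergodicity of rank one Finsler manifolds in these dimensions.

\medskip
\noindent{\bfseries Plan of the paper.} Section 2 recalls the Berwald connection and gives a criterion for $\wM$ to be bi-Lipschitz equivalent to $\R^n$. In Section 3 we describe the geodesic flow near an almost flat strip. Section 4 establishes the alternative, and Section 5 iterates it to prove Theorem \ref{thm:flat}. Sections 6 and 7 deduce Theorem \ref{thm:main} with the help of Pesin theory.

\section{Horizontal curves on Finsler manifolds}

For the facts recalled here see \cite{BCS} and \cite{Sh}. Let $\pi:SM\to M$ be the unit tangent bundle, $\phi_t$ the geodesic flow, $X$ its generator, and $m$ the Liouville probability measure. The fundamental tensor at $v\in SM$ is denoted by $g_v$. We identify the vertical space at $v$ with the $g_v$-orthogonal complement $v^\perp$.

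If $G^i$ are the spray coefficients, the \emph{Berwald connection} $\nabla$ on $\pi^*TM$ has Christoffel symbols $\partial^2G^i/\partial v^j\partial v^k$. It is torsion free. A curve $c$ in $SM$ can be viewed as a section of $\pi^*TM$ along itself, and then $\nabla c$ is the vertical part of $\dot c$. The curve is \emph{horizontal} if $\nabla c=0$. Every piecewise smooth path in $M$ has a unique horizontal lift to $SM$ with given initial point. The orbits of $\phi_t$ are horizontal.

We give $SM$ the Sasaki metric, with distance $d$. The length of a horizontal curve $c$ is thus the length of $\pi\circ c$ measured with $g_c$. Gronwall's inequality yields the following.

\begin{lemma}\label{lem:companion}
For every $\ell>0$ there is a constant $C$ with the following property. Let $c$ be a horizontal curve of length at most $\ell$ starting at $u$, and let $u'$ lie in the same fibre as $u$. Then the horizontal lift $c'$ of $\pi\circ c$ starting at $u'$ satisfies
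\[
d(c,c')\le C\,d(u,u'),\qquad
\operatorname{length}(c')\le\bigl(1+C\,d(u,u')\bigr)\operatorname{length}(c).
\]
\end{lemma}

Let $R_v$ be the Riemann curvature, so that the Jacobi equation reads $J''+R_{\dot\gamma}J=0$. The flat geodesics correspond to the closed invariant set
\[
\Lambda=\{v\in SM: R_{\phi_tv}=0\text{ for all }t\in\R\}.
\]
Let $\Omega$ be the curvature of $\nabla$, and let $\Omega^h$ be its restriction to pairs of horizontal vectors. We need three standard facts.

\begin{enumerate}
\item[(B1)] The components of $\Omega^h$ are constant linear combinations of second derivatives of $R_v$ with respect to $v$. For horizontal vector fields $Y,Z$, the vertical part of $[Y,Z]$ at $v$ is $-\Omega^h(Y,Z)v$.
\item[(B2)] We have $\nabla_Xg=0$. The linearization at $\dot\gamma$ of horizontal transport along a geodesic $\gamma$ is $\nabla$-parallel transport along $\dot\gamma$.
\item[(B3)] The horizontal derivative of $g$ is $-2\mathbf L$, where $\mathbf L=\nabla_X\mathbf C$ is the Landsberg tensor and $\mathbf C$ is the Cartan tensor. By the Ricci identity for $g$, we have $\nabla_X\mathbf L=0$ wherever $\Omega^h=0$.
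\end{enumerate}

\begin{proposition}\label{prp:leaf}
Suppose there is $v\in SM$ such that $\Omega^h$ vanishes along every horizontal curve starting at $v$. Then $\wM$ is bi-Lipschitz equivalent to $\R^n$.
\end{proposition}

\begin{proof}
Let $\sigma\mapsto c(t,\sigma)$ be a smooth family of horizontal curves starting at $v$, and put $\nu=\nabla_tc$. Then
\[
\nabla_\sigma\nu=\Omega(\partial_\sigma c,\partial_tc)\,c=O(|\nu|),\qquad \nu|_{\sigma=0}=0,
\]
so $\nu=0$. Hence the lifts of paths that are homotopic with fixed ends have the same endpoint. We obtain a smooth unit vector field $u$ on $\wM$ with $\nabla u=0$.

The connection $u^*\nabla$ on $T\wM$ is torsion free and flat, and the image of $u$ is invariant under $\phi_t$. We now use an argument of H.~Akbar-Zadeh \cite{AZ}. By (B2) and (B3), the components of $\mathbf C$ in a parallel orthonormal frame along an orbit in this image are affine functions of time. They are bounded, so $\mathbf L=0$ on the image of $u$. Therefore $u^*\nabla$ is the Levi-Civita connection of the Riemannian metric $g_u$, and $g_u$ is flat. Since $SM$ is compact, $g_u$ is uniformly equivalent to $F$. In particular it is complete, and $(\wM,g_u)$ is isometric to $\R^n$.
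\end{proof}

\section{Almost flat strips}

In Sections 3--5 we assume that $m(\Lambda)>0$. Let $A$ be the support of $m|_\Lambda$. It is compact and invariant, and $m(A)=m(\Lambda)$. Put $f=d(\cdot,A)$.

If a smooth function vanishes on $A$, then its differential vanishes at the density points of $A$, and these are dense in $A$. By induction, $R$ vanishes to infinite order on $A$. So (B1) and Taylor's formula give
\begin{equation}\label{eqn:eps}
\eps=\eps(\rho):=\max_{\{f\le3\rho\}}|\Omega^h|=O(\rho^j)\quad\text{as }\rho\to0,\text{ for every }j.
\end{equation}

\begin{definition}
Let $B(v,w)$ be the set of endpoints of horizontal curves of length less than $w$ that start at $v$. For $w,T,r>0$ let
\[
G(w,T,r)=\{v\in SM: f\le r\text{ on }B(\phi_tv,w)\text{ for all }|t|\le T\}.
\]
\end{definition}

Horizontal lifts depend continuously on their initial points, so these sets are closed. We think of $v\in G(w,T,r)$ as the core of a strip of width $w$ and length $T$.

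Fix $\bw\ge1$. From now on $C$ and the constants in $O(\cdot)$ depend only on $F$ and $\bw$. We use three parameters, chosen in the following order. First, $\eta\in(0,\frac1{20}]$ is sufficiently small in terms of $F$ and $\bw$. Next, $\theta\in(0,\frac14]$ is arbitrary for the moment. Finally, $\rho$ is sufficiently small in terms of $F,\bw,\eta,\theta$. Given $w$ and $T$ we write
\[
\tau=T/4,\qquad \alpha=\eta w,\qquad \delta=\alpha/\tau.
\]
We call $(w,T,r)$ \emph{admissible} if
\begin{equation}\label{eqn:adm}
w\le\bw,\qquad T\ge\rho^{-3},\qquad r\le2\rho,\qquad \eps\le\delta^2.
\end{equation}
In this case $\delta\le\bw\rho^3$.

Let $(w,T,r)$ be admissible and let $v\in G(w,T,r)$. We introduce coordinates along the orbit of $v$. Choose a parallel orthonormal frame $e_1(t),\dots,e_{n-1}(t)$ of $(\phi_tv)^\perp$. For $s\in\R^{n-1}$ write $s\cdot e(t)=\sum s_ie_i(t)$, and consider the system
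\[
\nabla_\sigma c=0,\quad \partial_\sigma(\pi\circ c)=a,\quad \nabla_\sigma a=0,
\qquad c(0)=\phi_tv,\quad a(0)=s\cdot e(t).
\]
For small $s$ put $u(t,s)=c(1)$ and $x(t,s)=\pi(u(t,s))$. Then $c(\sigma)=u(t,\sigma s)$, and $c|_{[0,1]}$ has length at most $2|s|$. For small $y\in\R^{n-1}$, let $\Psi(t,s,y)$ be the result of transporting the unit vector in the direction of $\phi_tv+y\cdot e(t)$ horizontally along $\sigma\mapsto x(t,\sigma s)$. Thus
\[
\Psi(t,s,0)=u(t,s),\qquad \pi(\Psi(t,s,y))=x(t,s).
\]

The construction depends smoothly on a point of the compact bundle of orthonormal frames. So the derivatives of $\Psi$ are bounded independently of $v$ and $t$. The differential of $\Psi$ at $(t,0,0)$ is an isometry. Consequently $\Psi$ is a local diffeomorphism on
\[
D=\{|t|\le T,\ |s|\le6\alpha,\ |y|\le4\delta\},
\]
and it distorts lengths by a factor $1+O(\alpha)$. It need not be injective; we always lift curves to $D$ by continuation. Since $12\alpha<w$, we have $u(t,s)\in B(\phi_tv,w)$ on $D$. Hence $f\circ\Psi\le2\rho+C\delta\le3\rho$, and $|\Omega^h|\le\eps$ on $\Psi(D)$.

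\begin{lemma}\label{lem:chart}
On $D$ the horizontal distribution is given by
\begin{equation}\label{eqn:hor}
dy=\Gamma_0\,dt+\sum_i\Gamma_i\,ds_i,\qquad \Gamma_0,\Gamma_i=O(\delta^2),
\end{equation}
and the components of $X$ are
\begin{equation}\label{eqn:X}
\dot t=1+O(\delta|s|+\delta^2),\qquad
\dot s=y+O(\delta|s|+\delta^2),\qquad
\dot y=O(\delta^2).
\end{equation}
\end{lemma}

\begin{proof}
The horizontal distribution is spanned by fields $Z_0=\partial_t+\Gamma_0\partial_y$ and $Z_i=\partial_{s_i}+\Gamma_i\partial_y$. The radial field $Y=\sum s_i\partial_{s_i}$ is horizontal by construction, and
\[
[Y,Z_0]=(Y\Gamma_0)\,\partial_y,\qquad [Y,Z_i]=-Z_i+(Y\Gamma_i+\Gamma_i)\,\partial_y.
\]
By (B1), both $Y\Gamma_0$ and $Y\Gamma_i+\Gamma_i$ are $O(\eps|s|)$. Integration along the rays $\sigma\mapsto(t,\sigma s,y)$ gives
\[
\Gamma_0(t,s,y)=\Gamma_0(t,0,y)+O(\eps),\qquad \Gamma_i=O(\eps).
\]
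The orbit of $v$ is horizontal and the frame is parallel, so (B2) gives $\Gamma_0(t,0,y)=O(|y|^2)$. Since $\eps\le\delta^2$, this proves \eqref{eqn:hor}.

Next we show that
\begin{equation}\label{eqn:ruled}
\partial_tx(t,s)=u(t,s)+O(\eps).
\end{equation}
Let $c(t,\sigma)=u(t,\sigma s)$, and put $a=\partial_\sigma(\pi\circ c)$, $J=\partial_t(\pi\circ c)$ and $\nu=\nabla_tc$. We have $\nabla_\sigma c=0$, $\nabla_\sigma a=0$ and $\nabla_\sigma J=\nabla_ta$. Therefore
\begin{align*}
\nabla_\sigma\nu&=\Omega(\partial_\sigma c,\partial_tc)\,c=O(\eps+|\nu|),\\
\nabla_\sigma^2(J-c)&=\Omega(\partial_\sigma c,\partial_tc)\,a=O(\eps+|\nu|).
\end{align*}
At $\sigma=0$ the fields $\nu$, $J-c$ and $\nabla_\sigma(J-c)=\nabla_ta$ vanish. Gronwall's inequality yields $\nu=O(\eps)$ and then \eqref{eqn:ruled}.

The $(t,s)$-components of $X$ are $\Theta(t,s,y)=(dx)^{-1}\Psi(t,s,y)$. By \eqref{eqn:ruled}, $\Theta(t,s,0)=(1,0)+O(\eps)$. By construction, $\Theta(t,0,y)=(1,y)+O(|y|^2)$. The second derivatives of $\Theta$ are bounded, so
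\[
\Theta(t,s,y)=(1,y)+O(|s||y|+|y|^2+\eps).
\]
This gives the first two equations in \eqref{eqn:X}. The third follows from \eqref{eqn:hor}, because $X$ is horizontal.
\end{proof}

\begin{corollary}\label{cor:drift}
Let $|y_0|\le2\delta$, $1\le\tau_1\le2\tau$ and $\alpha_1=\delta\tau_1$. For $|t|\le\tau_1$ we have $\phi_t\Psi(0,0,y_0)=\Psi(t',s,y)$ with
\[
|y|\le3\delta,\qquad |s|\le3\alpha_1,\qquad |t'-t|+|s-ty_0|\le C\alpha_1^2.
\]
\end{corollary}

\begin{proof}
As long as $|y|\le3\delta$, $|s|\le3\alpha_1$ and $|t'-t|\le\alpha_1$, the orbit stays in $D$. Then \eqref{eqn:X} gives $|y-y_0|\le C\alpha_1\delta$ and, since $\delta\le\alpha_1$, the last inequality of the statement. We have $\alpha_1\le2\eta\bw$. So for small $\eta$ these estimates strictly improve the three assumed bounds, which therefore persist for $|t|\le\tau_1$.
\end{proof}

\section{The basic alternative}

By compactness there are smooth vertical vector fields $V_1,\dots,V_N$ on $SM$, of norm at most one, such that for every $v$ the vectors $V_i(v)$ are $\frac1{200}$-dense in the unit ball of $v^\perp$. Let $\psi_i$ be the time-$\delta$ map of $V_i$. In the coordinates of Section 3,
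\begin{equation}\label{eqn:psi}
\psi_iv=\Psi(0,0,y_0),\qquad y_0\cdot e(0)=\delta V_i(v)+O(\delta^2).
\end{equation}

\begin{lemma}\label{lem:moves}
Let $(w,T,r)$ be admissible and let $G=G(w,T,r)$.
\begin{enumerate}
\item[(a)] If $v\in G$, then $\psi_iv\in G((1-\theta)w,\ \theta\tau,\ r+\rho^2)$ for every $i$.
\item[(b)] If $v,\psi_1v,\dots,\psi_Nv\in G$, then $\phi_{3\tau/4}v\in G((1+\frac\eta8)w,\ \frac\tau4,\ r+\rho^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $|t|\le\theta\tau$. Corollary \ref{cor:drift}, with $\tau_1=\theta\tau$, shows that $\phi_t\psi_iv$ lies in the fibre of a point $u(t',s)$ with $|s|\le3\theta\alpha$, at distance at most $C\delta$ from it. This point is joined to $\phi_{t'}v$ by a horizontal curve of length at most $6\theta\alpha$.

Let $c$ be a horizontal curve from $\phi_t\psi_iv$ of length less than $(1-\theta)w$. Lift $\pi\circ c$ from $u(t',s)$ and apply Lemma \ref{lem:companion}. Since
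\[
6\theta\eta w+(1+C\delta)(1-\theta)w<w,
\]
the lift ends in $B(\phi_{t'}v,w)$. So $f\le r+C\delta\le r+\rho^2$ at the endpoint of $c$.

(b) Let $t\in[\tau/2,\tau]$, and let $c$ be a horizontal curve from $\phi_tv$ of length less than $w+\alpha/8$. We must show that $f\le r+\rho^2$ at its endpoint. Since $v\in G$, we may assume that $c$ has length at least $w$.

Let $c_1$ be the initial part of $c$ of length $\alpha/4$, and let $c_2$ be the rest. By \eqref{eqn:hor}, the curve $c_1$ lifts to $D$ and ends at $\Psi(t_1,s_1,y_1)$, where
\[
|t_1-t|\le\alpha/3,\qquad |s_1|\le\alpha/3,\qquad |y_1|\le\delta.
\]
In particular $\tau/3\le t_1\le2\tau$, and so $|s_1|\le\delta t_1$. By \eqref{eqn:psi} and the density of the vectors $V_i(v)$, we can choose $i$ such that $\psi_iv=\Psi(0,0,y_0)$ with
\[
|t_1y_0-s_1|\le2\tau\Bigl(\frac\delta{200}+C\delta^2\Bigr)\le\frac\alpha{100}+C\alpha^2.
\]
For small $\eta$, Corollary \ref{cor:drift} now gives $\phi_{t_1}\psi_iv=\Psi(t_2,s_2,y_2)$ with
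\[
|(t_2,s_2)-(t_1,s_1)|\le\alpha/50,\qquad |y_2|\le3\delta.
\]

Starting at $\phi_{t_1}\psi_iv$, lift the straight segment from $(t_2,s_2)$ to $(t_1,s_1)$ horizontally. By \eqref{eqn:hor} the lift stays in $D$ and has length at most $\alpha/25$. It ends in the fibre of the initial point of $c_2$, at distance at most $C\delta$ from that point. Continue it by the horizontal lift of $\pi\circ c_2$. By Lemma \ref{lem:companion} the total length is less than
\[
\frac\alpha{25}+(1+C\delta)\Bigl(w-\frac\alpha8\Bigr)<w,
\]
where we used $C\delta\le\eta/20$. Since $\psi_iv\in G$, we have $f\le r$ at the endpoint of this curve. The endpoint of $c$ is at distance at most $C\delta\le\rho^2$ from it.
\end{proof}

\begin{proposition}\label{prp:alt}
Let $(w,T,r)$ be admissible, and put $T'=\theta T/4$ and $r'=r+\rho^2$. Then at least one of the following inequalities holds:
\begin{align}
m\bigl(G((1-\theta)w,T',r')\bigr)&\ge\Bigl(1+\frac1{4N}\Bigr)\,m\bigl(G(w,T,r)\bigr),\label{eqn:grow}\\
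m\bigl(G((1+\tfrac\eta8)w,T',r')\bigr)&\ge\frac12\,m\bigl(G(w,T,r)\bigr).\label{eqn:widen}
\end{align}
\end{proposition}

\begin{proof}
Write $G=G(w,T,r)$ and $E_i=\{v\in G:\psi_iv\notin G\}$. Suppose first that $m(E_i)\le m(G)/(2N)$ for all $i$. Then Lemma \ref{lem:moves}(b) applies on a set of measure at least $m(G)/2$. Since the flow preserves $m$ and $T'\le\tau/4$, we get \eqref{eqn:widen}.

Otherwise $m(E_i)>m(G)/(2N)$ for some $i$. The Jacobian of $\psi_i$ is $1+O(\delta)\ge\frac12$. Thus $\psi_iE_i$ is disjoint from $G$ and has measure at least $m(G)/(4N)$. By Lemma \ref{lem:moves}(a), the set $G\cup\psi_iE_i$ lies in $G((1-\theta)w,T',r')$. This gives \eqref{eqn:grow}.
\end{proof}

\section{Proof of Theorem 3}

Fix $\bw\ge1$, and fix $\eta$ as above. Choose a positive integer $k$, and then $\theta\in(0,\frac14]$, such that
\[
\Bigl(1+\frac1{4N}\Bigr)^k\ge\max\Bigl\{2,\frac1{m(A)}\Bigr\},\qquad
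(1-\theta)^k\Bigl(1+\frac\eta8\Bigr)\ge1+\frac\eta{16}.
\]
In particular $(1-\theta)^k\ge\frac12$.

We start with the triple $(\rho,T_0,\rho)$, where $T_0$ will be chosen shortly. Since $A$ is invariant and $f$ is $1$-Lipschitz, we have $A\subseteq G(\rho,T_0,\rho)$ for every $T_0$. As long as the current triple is admissible, we replace it by one supplied by Proposition \ref{prp:alt}.

Suppose that $(w,T,r)$ has been reached by using \eqref{eqn:grow} $p$ times and \eqref{eqn:widen} $q$ times. Then
\begin{equation}\label{eqn:mass}
1\ge m\bigl(G(w,T,r)\bigr)\ge\Bigl(1+\frac1{4N}\Bigr)^p\,2^{-q}\,m(A).
\end{equation}
Hence $p\le k(q+1)$, and therefore
\begin{equation}\label{eqn:width}
w=\rho\,(1-\theta)^p\Bigl(1+\frac\eta8\Bigr)^q\ge\frac\rho2\Bigl(1+\frac\eta{16}\Bigr)^q.
\end{equation}
If $w\le\bw$, it follows that
\[
p+q\le C_1\log(1/\rho),\qquad T=T_0(\theta/4)^{p+q}\ge T_0\,\rho^{C_2},
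\]
with constants $C_1,C_2$ that depend neither on $\rho$ nor on $T_0$. We set $T_0=\rho^{-C_2-3}$.

We claim that, for small $\rho$, every triple with $w\le\bw$ that is reached in this way is admissible. Indeed, $T\ge\rho^{-3}$ and $r=\rho+(p+q)\rho^2\le2\rho$. Moreover \eqref{eqn:width} gives
\[
\delta=4\eta w/T\ge2\eta\,\rho^{C_2+4},
\]
so $\eps\le\delta^2$ by \eqref{eqn:eps}.

Thus the procedure continues as long as $w\le\bw$, and this can last for only finitely many steps. It ends with a triple for which $w>\bw$ and $r\le3\rho$. The corresponding set $G(w,T,r)$ is nonempty by \eqref{eqn:mass}.

We have shown that the compact sets
\[
\{v\in SM: f\le3\rho\text{ on }B(v,\bw)\}
\]
are nonempty for all $\bw\ge1$ and $\rho>0$. They decrease as $\bw$ increases and as $\rho$ decreases, so they have a common point $v$. Every horizontal curve starting at $v$ lies in $A$, where $\Omega^h=0$. Proposition \ref{prp:leaf} completes the proof. \qed

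\section{Stable curves on surfaces without focal points}

Let $(M,F)$ be as in Theorem \ref{thm:main}, and assume in this section that $M$ is oriented. The group $\pi_1(M)$ has exponential growth, so Theorem \ref{thm:flat} gives
\begin{equation}\label{eqn:null}
m(\Lambda)=0.
\end{equation}
Let $H$ and $V$ be the horizontal and vertical lifts of the positively oriented unit vector in $v^\perp$, and let $K:SM\to\R$ be the flag curvature. Then $d\phi_t$ maps $y(0)H+y'(0)V$ to $y(t)H+y'(t)V$, where
\[
y''+K(\phi_tv)\,y=0.
\]

We recall Hopf's construction of the stable solution \cite{Ho2}. Let $j_v$ be the solution with $j_v(0)=0$ and $j_v'(0)=1$. For $T>0$ let $y_T$ be the solution with $y_T(0)=1$ and $y_T(T)=0$. Since there are no focal points, $y_T$ decreases on $(-\infty,T]$. Also $\partial_T\,y_T'(0)=j_v(T)^{-2}$. Hence $y_T$ converges to a positive nonincreasing solution $y^s$, and $\int_1^\infty j_v^{-2}<\infty$. As $j_v$ increases, Dini's theorem shows that
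\begin{equation}\label{eqn:div}
j_v(t)\to\infty\quad\text{as }t\to\infty,\text{ uniformly in }v.
\end{equation}
So $y^s$ is the only solution with $y(0)=1$ that is bounded on $[0,\infty)$. It follows that the bounded function $U^s(v)=(y^s)'(0)$ has a closed graph, and is therefore continuous.

Reversing time, we get a positive nondecreasing solution $y^u$ and a continuous function $U^u$. If $U^s(v)=U^u(v)$, then $y^s=y^u$ is constant and $v\in\Lambda$. Thus the continuous fields
\[
H^s=H+U^sV,\qquad H^u=H+U^uV
\]
span invariant line fields, are independent off $\Lambda$, and equal $H$ on $\Lambda$.

The Lyapunov exponents of $H^s$ and $H^u$ are the time averages of $U^s$ and $U^u$. By \eqref{eqn:null} and Birkhoff's theorem they differ almost everywhere. Their sum vanishes almost everywhere, by recurrence and the constancy of the Wronskian $y^sy^u(U^u-U^s)$. So they are nonzero almost everywhere, and Pesin theory applies. We use the following results, see \cite{BP} and \cite{PS}.

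\begin{enumerate}
\item[(P1)] There is an invariant set $\mathcal P$ of full measure with the following property. For $v\in\mathcal P$, the points whose forward orbits approach that of $v$ exponentially form an injectively immersed smooth open arc $W^s(v)$, and the flow contracts its tangent vectors. On sets of measure arbitrarily close to one, called blocks, $W^s(v)$ contains an arc of uniform size around $v$ that shrinks at a uniform rate. The same holds for $W^u(v)$ in backward time.
\item[(P2)] If $E$ is measurable and invariant, then for almost every $v\in E$ almost all points of $W^s(v)$ and of $W^u(v)$, with respect to arc length, belong to $E$.
\item[(P3)] The holonomy along the curves $W^s$ between two smooth surfaces transverse to them is absolutely continuous. In particular, it maps sets of positive area to sets of positive area.
\end{enumerate}

An integral curve of $H^s$ will be called a \emph{stable curve}, and the length of its parameter interval its \emph{width}. Width is uniformly comparable to length. For $t\ge0$ the map $\phi_t$ sends stable curves to stable curves, up to parametrization, and does not increase their width. The arcs $W^s(v)$ are stable curves, since their tangent vectors are contracted.

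The next two lemmas follow the usual proof of local ergodicity, cf.\ \cite{BG} and \cite{KB}.

\begin{lemma}\label{lem:long}
For almost every $v$, both components of $W^s(v)\setminus\{v\}$ have infinite length. The same holds for $W^u(v)$.
\end{lemma}

\begin{proof}
Almost every $v$ visits some block at times $t_1<t_2<\dots$ tending to infinity. For a suitable $\ell>0$, let $I_i\subseteq W^s(\phi_{t_i}v)$ be the arc of width $\ell$ issuing from $\phi_{t_i}v$ on a given side. After passing to a subsequence, we may assume that $\phi_{t_{i+1}-t_i}I_i$ lies in the inner half of $I_{i+1}$. The images under $\phi_{-t_i}$ of the outer halves of the $I_i$ are then nonoverlapping arcs of $W^s(v)$, each of width at least $\ell/2$. For $W^u$ we reverse time.
\end{proof}

For a measurable invariant set $E$, let $S(E)$ be the support of $m|_E$.

\begin{lemma}\label{lem:local}
If $E$ is measurable and invariant and $E'=SM\setminus E$, then $S(E)\cap S(E')\subseteq\Lambda$.
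\end{lemma}

\begin{proof}
Let $E_*$ be the set of $u\in\mathcal P$ such that almost every point of $W^s(u)$ lies in $E$. Define $E'_*$ in the same way. These sets are invariant, and by (P2) they agree with $E$ and $E'$ up to null sets. No curve $W^s(u)$ meets both of them.

Suppose that $z\in S(E)\cap S(E')$ and $z\notin\Lambda$. By (P2) and Lemma \ref{lem:long} there are points $v,v'$ arbitrarily close to $z$ whose unstable curves are infinitely long on both sides and lie almost entirely in $E_*$ and $E'_*$, respectively. Flowing these curves for a short time, we get smooth surfaces $\Sigma\ni v$ and $\Sigma'\ni v'$ tangent to $X$ and $H^u$, of a size independent of $v$ and $v'$. Almost all of $\Sigma$ lies in $E_*$, and almost all of $\Sigma'$ lies in $E'_*$.

The fields $X,H^u,H^s$ form a continuous frame near $z$. So if $v$ and $v'$ are close enough to $z$, every sufficiently long stable curve through a point of $\Sigma$ near $v$ crosses $\Sigma'$. We apply (P2) also to the invariant set on which Lemma \ref{lem:long} holds. This lets us choose $v$ so that $W^s(u)$ is infinitely long on both sides for almost every $u\in\Sigma$. By (P3), the curves $W^s(u)$ with $u\in\Sigma\cap E_*$ then meet $\Sigma'$ in a set of positive area. One of them meets $E'_*$, a contradiction.
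\end{proof}

Let $d_0$ be the distance on $\wM$ given by the lift of some Riemannian metric on $M$. For $u,v\in S\wM$ put
\[
d_\infty(u,v)=\sup_{t\ge0}d_0(\pi\phi_tu,\pi\phi_tv).
\]
We call $u$ and $v$ \emph{asymptotic} if $d_\infty(u,v)<\infty$. We use the same notation for a subset of $SM$ and for its preimage in $S\wM$.

\begin{lemma}\label{lem:asym}
Let $E$ be a measurable invariant set of positive measure.
\begin{enumerate}
\item[(i)] Every point of $S(E)$ is the midpoint of a stable curve of width $2$ contained in $S(E)$.
\item[(ii)] For $v\in S(E)$ and $x\in\wM$ there is a vector in $S(E)$ with foot point $x$ that is asymptotic to $v$.
\item[(iii)] Two asymptotic vectors with the same foot point are equal.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply (P2) to $E\cap S(E)$. It shows that $W^s(v)\subseteq S(E)$ for almost every $v\in E$. By Lemma \ref{lem:long}, the claim holds on a dense subset of $S(E)$. The general case follows from the Arzel\`a--Ascoli theorem and the continuity of $H^s$.

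(ii) From any $u\in S(E)$ we can move within $S(E)$ along integral curves of $\pm X$ and of $\pm H^s$. A move of parameter length $\ell$ leads to a vector $u'$ with $d_\infty(u,u')\le C_0\ell$. The four initial directions project to a $g_u$-orthonormal basis and its negative. So there is a uniform $c_0>0$ such that, if $\pi u\ne x$, one of the moves lowers $d_0(\pi u,x)$ by at least $c_0\ell$ for all small $\ell$.

Since $d_\infty$ is lower semicontinuous, the set
\[
\Bigl\{u\in S(E): d_\infty(v,u)\le\frac{C_0}{c_0}\bigl(d_0(\pi v,x)-d_0(\pi u,x)\bigr)\Bigr\}
\]
is compact, and it contains $v$. Let $u$ minimize $d_0(\pi u,x)$ on this set. The preceding observation forces $\pi u=x$.

(iii) There are no conjugate points, so geodesic polar coordinates $(r,\vartheta)$ about the common foot point cover the rest of $\wM$. In these coordinates the $d_0$-speed of a path is at least a fixed multiple of $|\dot r|+j_\vartheta(r)|\dot\vartheta|$. The two geodesics can be joined at time $t$ by a path of bounded length. By \eqref{eqn:div}, the variation of $\vartheta$ along this path tends to zero as $t\to\infty$.
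\end{proof}

\section{Proof of Theorem 4}

Ergodicity and the nonvanishing of the Lyapunov exponents pass from the orientation cover to $M$. To establish them we may therefore assume that $M$ is oriented.

Suppose that $E$ is an invariant set with $0<m(E)<1$, and let $E'=SM\setminus E$. The closed sets $S(E)$ and $S(E')$ are nonempty and cover the connected manifold $SM$. Hence
\[
Q=S(E)\cap S(E')
\]
is nonempty. It is compact and invariant, and $Q\subseteq\Lambda$ by Lemma \ref{lem:local}.

We claim that $Q$ is also invariant under the flow $h_s$ of $H$. Let $z\in Q$. By Lemma \ref{lem:asym}(i) there is a stable curve $c:[-1,1]\to S(E)$ with $c(0)=z$. After lifting to $S\wM$, each $c(s)$ is asymptotic to $z$. By Lemma \ref{lem:asym}(ii), applied to $E'$, some vector in $S(E')$ has the same foot point as $c(s)$ and is asymptotic to $z$. By Lemma \ref{lem:asym}(iii) this vector is $c(s)$. So $c$ lies in $Q\subseteq\Lambda$, where $H^s=H$. Thus $h_sz=c(s)\in Q$ for $|s|\le1$, which proves the claim.

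On $\Lambda$ we have $d\phi_t(H)=H$. Consequently, for $z\in Q$, the map
\[
\R^2\to\wM,\qquad (t,s)\mapsto\pi(\phi_th_sz)
\]
has partial derivatives that form an orthonormal basis for $g_{\phi_th_sz}$. Its differential and the inverse of its differential are therefore uniformly bounded. Such a map is a covering, and hence a bi-Lipschitz diffeomorphism onto $\wM$. This contradicts the exponential growth of $\pi_1(M)$. So the geodesic flow is ergodic.

Finally, the geodesic flow of a Finsler metric is a contact flow, and $m$ is its normalized contact volume. By a theorem of A.~Katok and K.~Burns \cite{KB}, a smooth contact flow on a closed manifold is Bernoulli on every ergodic component with nonzero Lyapunov exponents transverse to the flow. We saw in Section 6 that these exponents are nonzero almost everywhere. Hence the geodesic flow is Bernoulli. \qed

\end{document}
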